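# There is no cardinal preserving embedding of the universe into an inner model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if $j:V\to M$ is a nontrivial elementary embedding, then $M$ has a proper class of cardinals that are not cardinals in $V$. This answers a question of Caicedo in ZFC. The method also proves the Caicedo–Veličković conjecture for models with the same cofinalities, granted a proper class of strongly compact cardinals.

## 1. Introduction

Kunen [9] proved that there is no nontrivial elementary embedding $j:V\to V$. Caicedo [1] asked whether there can be a nontrivial $j:V\to M$ that is *cardinal preserving*, meaning that the inner model $M$ has the same cardinals as $V$. The best previous results are the following.

- Goldberg [5, Theorem 2.10], extending ideas of Caicedo and Woodin, showed that such an embedding implies the consistency of a strongly compact cardinal.
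- Goldberg [4, Theorem 6.6] refuted such embeddings assuming a proper class of almost strongly compact cardinals. They are also refuted by the Ultrapower Axiom [4].
- Goldberg and Thei [6] refuted in ZFC the cardinal preserving embeddings in the opposite direction, $j:M\to V$. They record as open whether ZFC alone refutes the case $j:V\to M$.

We settle this problem, in a local form.

**Theorem A.** *Let $j:V\to M$ be an elementary embedding into an inner model, with critical point $\kappa$. Let $\lambda>\kappa$ be any fixed point of $j$, and let $\Omega$ be the $\lambda$-th fixed point of the beth function above $\lambda$. Then some ordinal between $\lambda$ and $\Omega$ is a cardinal in $M$ but not in $V$.*

Since $j$ has arbitrarily large fixed points, $M$ and $V$ cannot even agree on a final segment of the cardinals. As in Kunen's theorem, we work in ZFC with the schemes extended to formulas mentioning $j$. We do not assume that $j$ is definable. We do not treat embeddings between two proper inner models.

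One motivation for the problem is the Caicedo–Veličković conjecture: models $W\subseteq V$ of Martin's Maximum (MM) with the same cardinals have the same $\omega_1$-sequences of ordinals (see [6, 12]). This is known when $V$ is a set forcing extension of $W$ with the same ordinals of cofinality $\omega$ and $\omega_1$ [12, Proposition 35]. We do not prove the full conjecture, but we remove the forcing hypothesis using large cardinals.

**Theorem B.** *Assume MM and that there is a proper class of strongly compact cardinals. Let $W$ be an inner model of ZFC with the same cardinals and the same ordinals of cofinality $\omega_1$ as $V$. Then every $\omega_1$-sequence of ordinals belongs to $W$.*

**Method.** Our proof resembles the scheme by which Cox and Eskew [2] play compactness against hugeness. They use approximation by small sets to show that the target model of an embedding inherits a combinatorial property from $V$, although it may lack the witnesses. Elementarity then reflects the property downward.

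Suppose that $j$ preserves cardinals. At suitable singular fixed points $\gamma$, it yields ultrafilters that are almost trivial on sets of size $2^\gamma$ but have very large ultrapowers slightly higher up. This is the hugeness. At a limit $\mu$ of $\kappa$ many such $\gamma$, it yields an ultrafilter that acts like a strongly compact measure, up to an error bounded below $\mu$. This is the compactness, and it forbids such large ultrapowers at $\mu$.

An approximation argument (Proposition 4) shows that they are forbidden in $M$ too, with no covering assumption on $M$. Reflecting from $\mu$ to some $\gamma$ gives the contradiction.

The use of indecomposable ultrafilters in this problem is due to Goldberg [4]. The arguments with clubs in $\sup j[\theta]$ go back to Ketonen [8] and Solovay [10].

## 2. Narrow ultrafilters

Cardinals, sizes and cofinalities are computed in $V$ unless indicated otherwise. We write $\gamma^{+a}$ for the $a$-th cardinal after $\gamma$, and put
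$$\gamma^*=\gamma^{+(\gamma+1)}.$$

A *model* is a transitive set or class satisfying ZFC without Power Set, formulated with Collection and the well-ordering principle. If $R$ is a model and $Z\in R$, an *$R$-ultrafilter* on $Z$ is an ultrafilter of the algebra $\mathcal P(Z)\cap R$. It need not belong to $R$. Given an elementary $\pi:R\to R'$ and $u\in\pi(Z)$, the $R$-ultrafilter *derived* from $\pi$ and $u$ is $\{A:u\in\pi(A)\}$.

**Definition.** Let $U$ be an $R$-ultrafilter on $Z$.

- $U$ is *$(\eta,\gamma)$-narrow* if every function $h:Z\to\mathcal P(\gamma)$ in $R$ takes at most $\eta$ values on some set in $U$.
- A *$(\theta,\nu)$-family* for $U$ is a sequence $\langle f_\alpha:\alpha<\theta\rangle\in R$ of functions $Z\to\nu$ such that, for each $\alpha$, the set $\{\beta:f_\beta=f_\alpha\bmod U\}$ is bounded in $\theta$.

Narrowness is a form of indecomposability. We use two standard observations.

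**(N)** Let $i$ be the ultrapower embedding of a countably complete $(\eta,\gamma)$-narrow $V$-ultrafilter. If $|x|\le 2^\gamma$, then each element of $i(x)$ lies in $i(y)$ for some $y\subseteq x$ with $|y|\le\eta$.

**(C)** Let $i:V\to P$ be elementary, with $P$ transitive, and let $\theta>\omega$ be regular. If $c$ is club in $\sup i[\theta]$, then $i^{-1}[c]$ is unbounded in $\theta$. This holds because $i$ is continuous at ordinals of cofinality $\omega$.

**Lemma 1.** *Let $\pi:R\to R'$ be an elementary embedding of models. Let $\gamma$ be a singular cardinal with $\pi(\gamma)=\gamma$ and $(2^\gamma)^R=(\gamma^+)^R=\gamma^+$. Suppose that $R$ is closed under $\operatorname{cf}(\gamma)$-sequences and that $\pi$ fixes every ordinal $\le\operatorname{cf}(\gamma)$. Then every $R$-ultrafilter derived from $\pi$ is $(\eta,\gamma)$-narrow for some infinite cardinal $\eta<\gamma$.*

*Proof.* Let $U$ be derived from $u\in\pi(Z)$, and let $h:Z\to\mathcal P(\gamma)$ be in $R$. Using a bijection in $R$, regard $h$ as a function into $\gamma^+$. Since $\pi(\gamma^+)=(\gamma^+)^{R'}\le\gamma^+$, there is $\beta<\gamma^+$ with $\pi(h)(u)<\pi(\beta)$.

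In $R$, write $\beta=\bigcup_{s<\operatorname{cf}(\gamma)}x_s$ with $|x_s|<\gamma$. Then $\pi(\beta)=\bigcup_s\pi(x_s)$, so $h^{-1}[x_s]\in U$ for some $s$. Thus every such $h$ takes fewer than $\gamma$ values on some set in $U$.

Suppose there is no uniform bound. Take infinite cardinals $\eta_s$, for $s<\operatorname{cf}(\gamma)$, cofinal in $\gamma$. Let $h_s$ witness that $U$ is not $(\eta_s,\gamma)$-narrow. The function $z\mapsto\langle h_s(z):s<\operatorname{cf}(\gamma)\rangle$ belongs to $R$ and is coded there by a function into $\mathcal P(\gamma)$. It takes at least $\gamma$ values on every set in $U$, a contradiction. ∎

**Lemma 2.** *Let $\pi:R\to R'$ be an elementary embedding of models. Let $\theta,\nu\in R$ be ordinals, where $\theta$ is a regular cardinal and $\mathcal P(\theta)\cap R\in R$. If $\operatorname{cf}^{R'}(\sup\pi[\theta])<\pi(\nu)$, then some $R$-ultrafilter derived from $\pi$ has a $(\theta,\nu)$-family.*

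*Proof.* Let $Z$ be the set of subsets of $\theta$ in $R$ of order type less than $\nu$. Choose $c\in\pi(Z)$ cofinal in $\sup\pi[\theta]$, and derive $U$ from $c$. Put $f_\alpha(z)=\operatorname{ot}(z\cap\alpha)$. The ordinals $\pi(f_\alpha)(c)=\operatorname{ot}(c\cap\pi(\alpha))$ are nondecreasing in $\alpha$ and not eventually constant. So each value occurs boundedly often. ∎

**Lemma 3.** *Let $\gamma$ be an infinite cardinal, and let $M$ be an inner model with the same cardinals as $V$ in $[\gamma,\gamma^*]$. If $\gamma<\operatorname{cf}^M(\rho)\le\gamma^*$, then $\operatorname{cf}^M(\rho)=\operatorname{cf}(\rho)$.*

*Proof.* The limit cardinals in $(\gamma,\gamma^*]$ have the form $\gamma^{+a}$ with $a\le\gamma$, so they are singular in $M$. Hence $\operatorname{cf}^M(\rho)$ is a successor cardinal, and is regular in $V$. ∎

## 3. Compactness bounds narrow ultrapowers

In the next proposition, neither ultrafilter is assumed to belong to $R$.

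**Proposition 4.** *Let $\eta\le\mu$ be infinite cardinals and let $\theta>\omega$ be regular. Let $R$ be a set model in which $\nu=(\mu^{+\xi})^R$ exists. Suppose that:*

*(a) $i:V\to P$ is the ultrapower embedding of a countably complete $(\eta,\eta)$-narrow $V$-ultrafilter, and $i(\eta)=\eta$;*

*(b) $U$ is an $(\eta,\mu)$-narrow $R$-ultrafilter with a $(\theta,\nu)$-family;*

*(c) $\operatorname{cf}^{i(R)}(\sup i[\theta])\le i(\mu)$.*

*Then $\theta\le(\tau^{+i(\xi)})^\eta$, where $\tau=\mu^\eta$.*

*Proof.* Let $Z$ be the underlying set of $U$, and let $\vec f=\langle f_\alpha:\alpha<\theta\rangle$ be the family.

**The small part of $P$.** Put
$$H=\bigcup\{i(x):|x|\le\eta\}.$$
This class has the following properties.

- **(H1)** $H$ contains the range of $i$. It is closed under $i(g)$ for every function $g$ of finitely many variables.
- **(H2)** If $w\in H$ and $|w|^P\le\eta$, then $w\subseteq H$.
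- **(H3)** Every subset of $H$ of size at most $\eta$ is contained in some $i(x)$ with $|x|\le\eta$. For such $x$, every subset of $i(x)$ that belongs to $P$ belongs to $H$.
- **(H4)** $|H\cap i(\mu)|\le\tau$.

Property (H1) and the first part of (H3) follow directly from the definition. For (H2), take $x$ of size at most $\eta$ with $w\in i(x)$. We may assume that all members of $x$ have size at most $\eta$, and then $w\subseteq i(\bigcup x)\subseteq H$. The second part of (H3) is (N) applied to $\mathcal P(x)$. For (H4), the set $H\cap i(\mu)$ is the union of the sets $i(x)$ for $x\in[\mu]^{\le\eta}$, and each of these has size at most $\eta$.

**Algebras of functions.** In $R$, choose bijections $e_\beta:\beta\to|\beta|^R$ for $\beta<\nu$. Put $e(\alpha,\beta)=e_\beta(\alpha)$ if $\alpha<\beta$, and $e(\alpha,\beta)=0$ otherwise. Let $\mathcal S$ consist of all sets $Y\in R$ of functions $Z\to\nu$ such that:

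- $|Y|^R=\mu$;
- $Y$ contains all constant functions with value below $\mu$;
- $Y$ is closed under pointwise application of $e$.

In $R$, any set of at most $\mu$ functions $Z\to\nu$ is contained in a member of $\mathcal S$.

For $Y\in\mathcal S$, write $z\sim_Y z'$ if
$$f(z)=g(z)\iff f(z')=g(z')\qquad\text{for all }f,g\in Y.$$
The map $z\mapsto\{(f,g)\in Y^2:f(z)=g(z)\}$ is coded in $R$ by a function into $\mathcal P(\mu)$. By (b), we can choose $A_Y\in U$ and $T_Y\subseteq Z$, with $|T_Y|\le\eta$, such that each $z\in A_Y$ is $\sim_Y$-equivalent to a member of $T_Y$.

Apply $i$ to these assignments, and keep the notation $\sim_Y,A_Y,T_Y$ for $Y\in i(\mathcal S)$. For these $Y$ we still have $|T_Y|^P\le\eta$. Because $Y$ contains the constants below $i(\mu)$,
$$z\sim_Yz',\quad f\in Y,\quad f(z)<i(\mu)\quad\Longrightarrow\quad f(z')=f(z).\tag{1}$$

By (c), there is a club $c\in i(R)$ in $\sup i[\theta]$ whose size in $i(R)$ is at most $i(\mu)$. Fix $Y\in i(\mathcal S)$ containing $i(\vec f)_\beta$ for all $\beta\in c$. By (C), the set $B=i^{-1}[c]$ is unbounded in $\theta$. For $\alpha\in B$ we have $i(f_\alpha)\in Y\cap H$.

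For $t\in T_Y$, put
$$Q_t=\{f(t):f\in Y\cap H\}\subseteq i(\nu).$$
Call $t$ *good* if $Q_t\cap i(\mu)\subseteq H$, and *bad* otherwise.

**Claim 1.** *If $t$ is good, then $|Q_t|\le\tau^{+i(\xi)}$.*

For $a\le i(\xi)$ let $\nu_a=(i(\mu)^{+a})^{i(R)}$. We show by induction that $|Q_t\cap\nu_a|\le\tau^{+a}$. The case $a=0$ follows from (H4), and limit stages follow by taking unions.

By (H1), $Q_t$ is closed under $i(e)$. So if $\beta\in Q_t\cap\nu_{a+1}$, the map $\alpha\mapsto i(e)(\alpha,\beta)$ injects $Q_t\cap\beta$ into $Q_t\cap\nu_a$. Thus every proper initial segment of $Q_t\cap\nu_{a+1}$ has size at most $\tau^{+a}$, which gives the successor step. Since $\nu_{i(\xi)}=i(\nu)$, the claim follows.

**Claim 2.** *There is $A\in i(U)$ such that each $z\in A$ is $\sim_Y$-equivalent to a good member of $T_Y$.*

For each bad $t$, choose $g_t\in Y\cap H$ with $g_t(t)\in i(\mu)\setminus H$. By (H3), there is $x$ of size at most $\eta$ such that all the $g_t$ lie in $i(x)$. Also by (H3), the approximation $w=Y\cap i(x)$ belongs to $H$.

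Let $G:\mathcal P(x)\to\mathcal S$ assign to each subset of $x$ a member of $\mathcal S$ containing it, whenever there is one. Put $Y'=i(G)(w)$. Since $w\subseteq Y\in i(\mathcal S)$, elementarity gives $w\subseteq Y'$. In particular, every $g_t$ lies in $Y'$. By (H1), both $Y'$ and $T_{Y'}$ belong to $H$. By (H2), $T_{Y'}\subseteq H$.

Let $A=A_Y\cap A_{Y'}$, and let $z\in A$. Choose $t\in T_Y$ and $t'\in T_{Y'}$ with $z\sim_Yt$ and $z\sim_{Y'}t'$. If $t$ were bad, two applications of (1) would give
$$g_t(t)=g_t(z)=g_t(t').$$
But $g_t$ and $t'$ belong to $H$, so $g_t(t')\in H$ by (H1). This contradicts the choice of $g_t$ and proves the claim.

**Counting.** To each $\alpha\in B$ assign the vector
$$v_\alpha=\langle i(f_\alpha)(t):t\text{ good}\rangle\in\prod_{t\text{ good}}Q_t.$$
Suppose that $\alpha,\beta\in B$ and $f_\alpha\ne f_\beta\bmod U$. Then $i(f_\alpha)$ and $i(f_\beta)$ differ on a set in $i(U)$, and hence at some $z\in A$. They also differ at a good $t$ with $t\sim_Yz$. So $v_\alpha\ne v_\beta$.

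Since $B$ is unbounded and $\theta$ is regular, the functions $f_\alpha$ for $\alpha\in B$ represent $\theta$ many classes modulo $U$. By Claim 1, there are at most $(\tau^{+i(\xi)})^\eta$ vectors. ∎

## 4. Proof of Theorem A

Suppose that $M$ and $V$ have the same cardinals between $\lambda$ and $\Omega$.

Let $\langle\gamma_s:s\le\lambda\rangle$ enumerate the first $\lambda+1$ beth fixed points above $\lambda$, so that $\Omega=\gamma_\lambda$. Every beth fixed point of $V$ is a beth fixed point of $M$, so $j(\gamma_s)\le\gamma_{j(s)}$. Hence $j(\Omega)=\Omega$, and $j(\gamma_s)=\gamma_s$ for $s<\kappa$. Also $\operatorname{cf}(\gamma_s)<\kappa$ for $s<\kappa$.

The interval $(\lambda,\Omega)$ is closed under $j$ and under $\gamma\mapsto\gamma^*$. All cardinals compared between $M$ and $V$ below lie in this interval.

Put $\mu=\gamma_\kappa$ and
$$\langle\gamma'_s:s<j(\kappa)\rangle=j(\langle\gamma_s:s<\kappa\rangle).$$
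By continuity, $\mu=\gamma'_\kappa<j(\mu)$. Since $j(\mu)$ is a beth fixed point of $M$, it is a limit cardinal and
$$\mu^*<j(\mu).$$

### Step 1. Cardinal arithmetic

We first show that $\nu^\omega\le\nu^+$ for every cardinal $\nu\in[\mu,j(\mu))$. We have $\mu^\omega=\mu$, since $\mu$ is a strong limit of uncountable cofinality. By Hausdorff's formula, a least counterexample $\nu$ is a limit cardinal. It satisfies $\sigma^\omega<\nu$ for all $\sigma<\nu$, and therefore has cofinality $\omega$.

Let $\theta=\nu^+$ and $\rho=\sup j[\theta]$. The cardinal $j(\theta)=j(\nu)^+$ is regular and greater than $\theta$, so $\rho<j(\theta)$. Since $j(\nu)$ is singular in $M$, we get $\operatorname{cf}^M(\rho)<j(\nu)=\sup j[\nu]$. Fix a cardinal $\sigma<\nu$ with $\operatorname{cf}^M(\rho)\le j(\sigma)$.

For limit $\beta<\theta$, choose a club $c_\beta\subseteq\beta$ of order type $\operatorname{cf}(\beta)$. Let $c=j(\vec c)_\rho$ and $B=j^{-1}[c]$. By (C), $|B|=\theta$. If $x\subseteq B$ is countable, then $j(x)=j[x]\subseteq c$. By elementarity, $x\subseteq c_\beta$ for some $\beta<\theta$ with $|c_\beta|\le\sigma$. Hence $\theta^\omega\le\theta\cdot\sigma^\omega=\theta$, contradicting the choice of $\nu$.

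Because cardinals agree, $M$ also satisfies $\nu^\omega\le\nu^+$ on $[\mu,j(\mu))$, a final segment of $j(\mu)$. By elementarity, the inequality holds in $V$ on a final segment of $\mu$. So it holds on $[\alpha,j(\mu))$ for some $\alpha<\mu$. Fix $s_0<\kappa$ with $\gamma_{s_0}>\alpha$.

We use Silver's theorem in the following form [7, Lemma 8.14]. Let $\nu$ be singular of uncountable cofinality, with $\sigma^{\operatorname{cf}(\nu)}<\nu$ for all $\sigma<\nu$. If $\sigma^\omega\le\sigma^+$ for all sufficiently large cardinals $\sigma<\nu$, then $\nu^{\operatorname{cf}(\nu)}=\nu^+$.

It follows that, for $s_0\le s\le\kappa$,
$$2^{\gamma_s}=\gamma_s^+,\qquad\text{and}\qquad \nu^\eta\le\nu^+\ \text{ whenever }\ \eta<\gamma_s\le\nu<j(\mu).\tag{2}$$
The first assertion holds because $2^{\gamma_s}=\gamma_s^{\operatorname{cf}(\gamma_s)}$. The second follows from it by induction on $\nu$. At successors use Hausdorff's formula. At limit cardinals $\nu>\gamma_s$, we have $\nu^\eta=\nu$ if $\operatorname{cf}(\nu)>\eta$, and $\nu^\eta=\nu^{\operatorname{cf}(\nu)}=\nu^+$ otherwise.

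In particular, Lemma 1 applies to $j$ at every $\gamma_s$ with $s_0\le s<\kappa$.

### Step 2. Compactness at $\mu$

Let $\rho=\sup j[\mu^*]$. Then $\rho\le j(\mu)^*$ and $\operatorname{cf}(\rho)=\mu^*<j(\mu)$. Lemma 3, applied at $j(\mu)$, gives $\operatorname{cf}^M(\rho)\le j(\mu)$.

Take a club $c\in M$ in $\rho$ with $|c|^M\le j(\mu)$. By (C), there is $b:\mu^*\to\mu^*$ mapping $j^{-1}[c]$ onto $\mu^*$. The set $u=j(b)[c]$ satisfies
$$j[\mu^*]\subseteq u\in j([\mu^*]^{\le\mu}).$$

Let $D$ be the $V$-ultrafilter derived from $j$ and $u$. It is a $\kappa$-complete fine ultrafilter on $[\mu^*]^{\le\mu}$. Let $i:V\to P$ be its ultrapower embedding. The set $[\mathrm{id}]_D$ covers $i[\mu^*]$ and has size at most $i(\mu)$ in $P$. Therefore
$$\operatorname{cf}^P(\sup i[\theta])\le i(\mu)\qquad\text{for all regular }\theta\le\mu^*.\tag{3}$$
Since $j$ factors through $i$, we also have $i(\gamma_s)=\gamma_s$ for $s<\kappa$.

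By Lemma 1, for each limit $s\in(s_0,\kappa)$ there is $r(s)\in[s_0,s)$ such that $D$ is $(\gamma_{r(s)},\gamma_s)$-narrow. By Fodor's lemma, one value $r$ works for unboundedly many $s$. Hence
$$D\text{ is }(\gamma_r,\gamma_s)\text{-narrow for every }s<\kappa.\tag{4}$$

Now put
$$\zeta=\gamma_{r+1}^{+\kappa},\qquad \xi=j(\zeta)=\gamma_{r+1}^{+j(\kappa)}.$$
Then $\zeta^{++}<\xi$ and $\xi^{++}<\gamma_{r+2}$. By (4) and (N), $i(\xi)$ is the union of the sets $i(y)$ for $y\in[\xi]^{\le\gamma_r}$. Each of these has size at most $\gamma_r$. So (2) gives $|i(\xi)|\le\xi^{\gamma_r}\le\xi^+$, that is,
$$i(\xi)<\xi^{++}.\tag{5}$$

### Step 3. The bound holds in $M$

Let $\Phi(\gamma,\zeta)$ be the following first-order statement:

> For some $\eta<\gamma$, there is an $(\eta,\gamma)$-narrow ultrafilter with a $(\gamma^{+(\zeta^{++}+1)},\gamma^{+\zeta})$-family.

We claim that $M\models\neg\Phi(\mu,\xi)$.

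Otherwise, let $U\in M$ and $\eta<\mu$ be witnesses. Increasing $\eta$, we may assume that $\eta=\gamma_s$ for some $s\in[r,\kappa)$. Put $\theta=\mu^{+(\xi^{++}+1)}$, so that $\theta<\mu^*$. Let $R=(H_\chi)^M$ for a sufficiently large regular $\chi$.

We check the hypotheses of Proposition 4. Hypothesis (a) follows from (4) and $i(\gamma_s)=\gamma_s$. Hypothesis (b) holds by the choice of $U$. By Lemma 3, every $\beta\le\theta$ with $\operatorname{cf}(\beta)\le\mu$ has $\operatorname{cf}^R(\beta)\le\mu$. Applying $i$ to this statement and using (3) gives (c).

By (2), $\mu^\eta\le\mu^+$. As $i(\xi)$ is infinite, Proposition 4, (2) and (5) yield
$$\theta\le(\mu^{+i(\xi)})^\eta\le\mu^{+(i(\xi)+1)}<\theta.$$
This contradiction proves the claim.

### Step 4. Reflection

Recall that $\mu=\gamma'_\kappa$ and $\xi=j(\zeta)$. So $M$ satisfies that $\Phi(\gamma'_s,j(\zeta))$ fails for some $s\in[r+2,j(\kappa))$. By elementarity, there is $s\in[r+2,\kappa)$ such that $\Phi(\gamma_s,\zeta)$ fails in $V$.

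Write $\gamma=\gamma_s$, $\theta=\gamma^{+(\zeta^{++}+1)}$ and $\rho=\sup j[\theta]$. Since $j(\gamma)=\gamma$ and $\xi^{++}<\gamma$,
$$\gamma<\theta=\operatorname{cf}(\rho)\le\operatorname{cf}^M(\rho)\le j(\theta)=\gamma^{+(\xi^{++}+1)}<\gamma^*.$$
Lemma 3 and the inequality $\zeta^{++}<\xi$ now give
$$\operatorname{cf}^M(\rho)=\theta<\gamma^{+\xi}=j(\gamma^{+\zeta}).$$

By Lemma 2, some ultrafilter derived from $j$ has a $(\theta,\gamma^{+\zeta})$-family. By Lemma 1, it is $(\eta,\gamma)$-narrow for some $\eta<\gamma$. So $\Phi(\gamma,\zeta)$ holds. This contradiction proves Theorem A. ∎

## 5. Proof of Theorem B

We use three known theorems.

- **Foreman–Magidor–Shelah [3].** MM implies $2^{\omega_1}=\omega_2$. It also implies that, for regular $\theta\ge\omega_2$, any $\omega_1$ stationary subsets of $\{\beta<\theta:\operatorname{cf}(\beta)=\omega\}$ reflect at a common ordinal below $\theta$ of cofinality $\omega_1$.
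- **Veličković [11].** If MM holds and $W$ is an inner model with $\omega_2^W=\omega_2$, then $\mathcal P(\omega_1)\subseteq W$.
- **Solovay [10].** If $\delta$ is strongly compact and $\nu\ge\delta$ is regular, then $\nu^{<\delta}=\nu$.

Let $\gamma$ be the supremum of an increasing $\omega$-sequence of strongly compact cardinals. It suffices to show that every function $\omega_1\to\gamma$ lies in $W$. By Solovay's theorem, $2^\gamma=\gamma^+$, and $\nu^\eta\le\nu^+$ whenever $\eta<\gamma\le\nu$. As cardinals agree, $(2^\gamma)^W=\gamma^+$.

Call a set $B\subseteq W$ *tame* if each subset of $B$ of size at most $\omega_1$ is contained in a member of $W$ of size at most $\omega_2$. Finite unions of tame sets are tame. Every function $\omega_1\to\omega_2$ is bounded, so it lies in $W$ by Veličković's theorem. Hence every sequence of length at most $\omega_1$ from a tame set lies in $W$. We will show that $\gamma$ is tame.

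### Step 1. Every successor cardinal $\theta=\nu^+\ge\omega_2$ has an unbounded tame subset

We combine an Ulam matrix with stationary reflection. In $W$, choose surjections $g_\beta:\nu\to\beta$ for $0<\beta<\theta$. Put
$$S_{\epsilon,\alpha}=\{\beta<\theta:\operatorname{cf}(\beta)=\omega,\ g_\beta(\epsilon)=\alpha\}.$$
For each $\alpha<\theta$, there is $\epsilon<\nu$ such that $S_{\epsilon,\alpha}$ is stationary in $V$. So a single $\epsilon$ works for all $\alpha$ in some unbounded $B\subseteq\theta$.

Let $x\subseteq B$ have size at most $\omega_1$. The sets $S_{\epsilon,\alpha}$ for $\alpha\in x$ reflect at a common ordinal of cofinality $\omega_1$. This ordinal has a club $c\in W$ of order type $\omega_1$ with $0\notin c$. Then $x\subseteq\{g_\beta(\epsilon):\beta\in c\}\in W$. So $B$ is tame.

### Step 2. A tame elementary submodel

By Step 1, fix a tame $B\subseteq\gamma^*$ such that $\gamma\in B$ and $B$ is unbounded in both $\gamma^+$ and $\gamma^*$. Fix a regular $\chi>2^{\gamma^*}$ and a well-ordering ${\lhd}\in W$ of $(H_\chi)^W$.

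Each $x\in[B]^{\le\omega_1}$ lies in $W$. Working in $W$, let $N_x$ be the least elementary submodel of $((H_\chi)^W,\in,\lhd)$ that includes $x$ and is closed under $\omega$-sequences. It has size at most $\omega_2$. So it is tame, and is closed under $\omega$-sequences in $V$ too.

Let $N=\bigcup_xN_x$. Every subset of $N$ of size at most $\omega_1$ is contained in a single $N_x$. Thus $N$ is a tame elementary submodel closed under $\omega$-sequences. It remains to prove that $\gamma\subseteq N$.

Let $\pi:R\to(H_\chi)^W$ be the inverse of the transitive collapse of $N$. The cardinals $\gamma^+$ and $\gamma^*$ belong to $N$, and $N$ is unbounded in each, so $\pi$ fixes both. The ordinal $\pi^{-1}(\gamma)\le\gamma$ is the largest $R$-cardinal below $\gamma^+$, so it equals $\gamma$. Hence $(2^\gamma)^R=(\gamma^+)^R=\gamma^+$, and Lemma 1 applies to $\pi$ at $\gamma$.

### Step 3. The embedding $\pi$ is the identity on $\gamma$

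Suppose instead that $\pi$ has critical point $\xi<\gamma$. Then $\xi$ is infinite and $\pi(\xi)\ge\xi+\omega$. Put $\theta=\gamma^{+(\xi+2)}$ and $\nu=(\gamma^{+\xi})^R$. Since $\pi(\theta)<\gamma^*$, Lemma 3 gives
$$\operatorname{cf}^W(\sup\pi[\theta])=\theta<\gamma^{+\pi(\xi)}=\pi(\nu).$$
By Lemmas 1 and 2, there are an infinite cardinal $\eta<\gamma$ and an $(\eta,\gamma)$-narrow $R$-ultrafilter with a $(\theta,\nu)$-family.

Let $K$ be the set of $R$-cardinals in $(\gamma,\theta]$. The embedding $\pi$ maps $K$ into the set of cardinals in $(\gamma,\pi(\theta)]$. Since $\pi(\theta)$ is regular in $W$ and below $\gamma^*$, it is below $\gamma^{+\gamma}$. Hence $|K|<\gamma$.

Choose a strongly compact $\delta<\gamma$ above $\eta$, $\xi$ and $|K|$. Let $i:V\to P$ be the ultrapower embedding of a $\delta$-complete fine ultrafilter on $[\theta]^{<\delta}$. Hypotheses (a) and (b) of Proposition 4 hold with $\mu=\gamma$.

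To check (c), let $\rho=\sup i[\theta]$. By fineness, $\operatorname{cf}^P(\rho)<i(\delta)$. Suppose that $\operatorname{cf}^{i(R)}(\rho)>i(\gamma)$. Then this cofinality belongs to $i(K)=i[K]$, so it equals $i(\sigma)$ for some $\sigma\in K$. Thus $\operatorname{cf}^P(\rho)=i(\operatorname{cf}(\sigma))$, which forces $\operatorname{cf}(\sigma)<\delta$. But then $\operatorname{cf}^P(\rho)<\delta$, contradicting $\operatorname{cf}(\rho)=\theta$. So (c) holds.

Since $i(\xi)=\xi$ and $\gamma^\eta=\gamma^+$, Proposition 4 gives
$$\gamma^{+(\xi+2)}=\theta\le(\gamma^{+\xi})^\eta\le\gamma^{+(\xi+1)},$$
a contradiction. Therefore $\gamma\subseteq N$, and $\gamma$ is tame. ∎
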